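\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\length}{\operatorname{length}}
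\newcommand{\ord}{\operatorname{ord}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\title[Infinite slope forms are distributions on the Sen locus]{Overconvergent modular forms of infinite slope are distributions on the Sen locus of the Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and $p$ any prime. We identify the space of overconvergent Hilbert cusp forms of weight $\kappa$ killed by the $U$-operators with the continuous dual of a ring of rigid analytic functions: those on the locus, in the generic fiber of the big Hecke algebra, where $\kappa$ gives a Hodge-Tate-Sen weight. There is no hypothesis on the Galois representations or on the weight, and the identification holds in families. As a consequence, there is an eigenvariety for forms of infinite slope. It is cut out by the Sen polynomials, has dimension $2[F:\Q]$, and is flat over weight space. Gouv\^ea's conjecture and its converse are the case of Dirac distributions. The proof makes no use of the $p$-adic Langlands correspondence. Instead, we spread overconvergence along the Sen locus by combining a length estimate, which comes from the Hodge-Tate period map, with Izumi's inequality.
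\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We give a Galois-theoretic description of the space of overconvergent cusp forms of infinite slope over any totally real field (Theorem \ref{thm:main}). It yields an eigenvariety for these forms (Corollary \ref{cor:eigenvariety}), and it decides which $p$-adic eigensystems are overconvergent in a given weight (Corollary \ref{cor:gouvea}).

Gouv\^ea \cite[Conjecture 4]{Gou} predicted the Hodge-Tate-Sen weights of an overconvergent elliptic eigenform, and guessed that these weights characterize overconvergence. The prediction was proved by Howe \cite{Howe}, under mild hypotheses, and by Pan \cite{Pan, PanNote}. The papers \cite{Howe, Pan} work by realizing overconvergent forms as highest weight vectors in completed cohomology. Pan also proved a converse for eigensystems that are irreducible at $p$, using the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$. For extensions of Pan's methods to Hilbert modular varieties, see \cite{Jiang, JP}.

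The converse in \cite{Pan} concerns one eigensystem at a time. In finite slope, the compactness of $U_p$ assembles eigenforms into the eigencurve \cite{CM}, whose Galois-theoretic meaning was found by Kisin \cite{Kisin}. On the kernel of $U_p$ this tool is lost, and eigenforms move in families even when the weight is fixed. We show that the kernel nevertheless has a simple description, as a space of distributions.

\subsection{Summary of notation}\label{ss:notation}
We fix:
\begin{enumerate}
\item a prime $p$, the field $C=\mathbb{C}_p$, and a sufficiently large finite extension $E\subset C$ of $\Q_p$;
\item a totally real field $F$ of degree $d$, with finite adeles $\A_f$, embeddings $\tau:F\to E$, and $\cO_p=\cO_F\otimes\Z_p$;
\item a continuous central character $\psi:\A_f^\times/F^\times\to\cO_E^\times$, equal on an open subgroup of $\cO_p^\times$ to a power $\Nm^w$ of the norm, $w\in\Z$;
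\item a tame level $K_1(\fn)$, such that $\psi$ is unramified outside $p\fn$ and, for each prime $\fl\mid\fn$, the exponent of $\fl$ in $\fn$ is at least $2$ and exceeds the conductor exponent of $\psi_\fl$.
\end{enumerate}
Any continuous central character over $\overline{\Q}_p$ can be brought to the form (3) by twisting, and (4) can be arranged by enlarging $\fn$.

Let $\cW$ be the $d$-dimensional rigid space of characters of $\cO_p^\times$. A \emph{weight} is a map $\kappa:\Sp A\to\cW$ with $A$ an affinoid $C$-algebra. It has derivatives $\Lie_\tau\kappa\in A$. If $A=C$ and these are integers, we call $\kappa$ \emph{locally algebraic}; the usual weight is then $k_\tau=2\,\Lie_\tau\kappa-w$.

\subsection{Distributions and the main result}

\subsubsection{Depleted forms}
Let $\V_\kappa$ be the space of Katz $p$-adic cusp forms of weight $\kappa$, tame level $K_1(\fn)$ and central character $\psi$. Let $S^\dagger_\kappa\subset\V_\kappa$ be the subspace of overconvergent forms. We call a form \emph{depleted} if it is killed by $U_v$ for all $v\mid p\fn$; for $F=\Q$ this means that $a_n=0$ unless $n$ is prime to $p\fn$. Every eigensystem that occurs in $\V_\kappa$ or in $S_\kappa^\dagger$ occurs in a depleted form of the same kind.

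Let $\T$ be the big Hecke algebra, topologically generated by the operators $T_\fa$ for $\fa$ prime to $p\fn$. A depleted form $f$ is determined by the functional $t\mapsto a_1(tf)$, and the duality of Katz and Hida reads
\begin{equation}\label{eq:katz}
\V_\kappa^{\dep}=\Hom^{\cts}_{\cO_E}(\T,A).
\end{equation}
The right-hand side does not depend on the weight. We want to know which functionals come from overconvergent forms.

\subsubsection{The Sen locus}
Let $\cX$ be the rigid generic fiber of $\T$. Each point $x\in\cX$ has a semisimple two-dimensional Galois representation $\rho_x$. For each $\tau$ there is a monic quadratic polynomial $P_\tau\in\cO(\cX)[Y]$ whose roots at $x$ are the $\tau$-Hodge-Tate-Sen weights of $\rho_x$. We define
\[ \cZ=\{(x,\kappa)\;:\;P_\tau(\Lie_\tau\kappa)(x)=0\text{ for all }\tau\}\subset\cX\times\cW, \qquad \cZ_\kappa=\cZ\times_{\cW}\Sp A. \]
The fiber $\cZ_\kappa$ keeps its possibly non-reduced structure. It is quasi-Stein, so $\cO(\cZ_\kappa)$ is a Fr\'echet algebra.

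\begin{maintheorem}\label{thm:main}
For every weight $\kappa:\Sp A\to\cW$, the duality (\ref{eq:katz}) restricts to a Hecke-equivariant isomorphism
\[ S_\kappa^{\dagger,\dep}=\Hom_A^{\cts}\big(\cO(\cZ_\kappa),A\big). \]
\end{maintheorem}

For $A=C$, this says that a depleted $p$-adic cusp form is overconvergent exactly when its functional extends continuously from $\T$ to $\cO(\cX)$ and vanishes on the ideal generated by the $P_\tau(\Lie_\tau\kappa)$. The form need not be an eigenform.

\begin{remark}
For $F=\Q$ and integral weight, the inclusion $\subset$ is essentially the result of Pan's note \cite{PanNote}. Our proof of this inclusion adapts Pan's argument, which in turn rests on Scholze's fake Hasse invariants \cite{Scholze}. The substance of Theorem \ref{thm:main} is the inclusion $\supset$.
\end{remark}

\begin{remark}
Depletion at $p$ is needed. Let $F=\Q$, let $f$ be a depleted overconvergent eigenform, and let $|u|<1$. Then $\sum_i u^if(q^{p^i})$ is a $p$-adic eigenform with the same weight and Galois representation as $f$. Since $U_p$ is compact, it is overconvergent for only countably many $u$.
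\end{remark}

\subsubsection{The idea of the proof}
Overconvergence of a $p$-adic form amounts to the exponential decay of the coefficients in its Katz expansion. By (\ref{eq:katz}), these coefficients are given by uniformly bounded analytic functions $b_\alpha$ of the eigensystem and the weight. We must show that the $b_\alpha$ decay exponentially on every affinoid in $\cZ$.

We know that they decay when paired with forms of a fixed radius of overconvergence. On a small polydisc in the flag variety, the Hecke operators commute with multiplication by the $d$ Hodge-Tate coordinates. They also commute with the $d$ weight coordinates. It follows that vanishing modulo $p^\ell$ against these forms imposes on the order of $\ell^{2d+1}$ conditions on a bounded function. On the other hand, the vanishing of adjoint Selmer groups \cite{NT} gives $\dim\cZ\le 2d$, so no larger order of growth is possible. In this situation Izumi's inequality forces a function satisfying the conditions to be exponentially small in $\ell$ on every affinoid of an entire irreducible component of $\cZ$. This is analogous to the use of the two-constants theorem in Hartogs-type extension theorems over $\mathbb{C}$. It gives the decay on the components through classical points. Theta operators and twists then reach the remaining components.

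\subsubsection{An eigenvariety in infinite slope}
We call an eigenform normalized if $a_1=1$.

\begin{maincorollary}\label{cor:eigenvariety}\hfill
\begin{enumerate}
\item For every affinoid $C$-algebra $A$, the set $\cZ(A)$ is the set of pairs consisting of a weight $\kappa$ over $A$ and a normalized eigenform in $S^{\dagger,\dep}_\kappa$.
\item The space $\cZ$ is reduced, of pure dimension $2d$, and flat over $\cW$.
\item A set of points of $\cZ(C)$ with weights in a fixed affinoid is contained in a quasi-compact subset of $\cZ$ if and only if the corresponding eigenforms have a common radius of overconvergence.
\end{enumerate}
\end{maincorollary}

Thus every depleted overconvergent eigenform moves in a $d$-dimensional overconvergent family of constant weight, and it also deforms in every direction of weight space. By (2), $\cX$ has pure dimension $2d$. For $F=\Q$ this recovers the dimension of the Hecke algebra, for which see \cite{GM} and, at $p=2$, \cite{OAI}.

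\subsubsection{The case of a single eigensystem}

\begin{maincorollary}\label{cor:gouvea}
Let $x\in\cX(\overline{\Q}_p)$ and $\kappa\in\cW(\overline{\Q}_p)$. The eigensystem $x$ occurs in $S^\dagger_\kappa$ if and only if, for every $\tau$, the number $\Lie_\tau\kappa$ is a $\tau$-Hodge-Tate-Sen weight of $\rho_x$.
\end{maincorollary}

\begin{remark}
For $F=\Q$ and $\kappa=1$ we have $k=-w$, and the condition says that the weights are $0$ and $1-k$; our $\rho_x$ is dual to the representation in \cite{Howe}. For $k\ne1$, Howe's cup product embeds all of the distributions on $\cZ_\kappa$ into completed cohomology as highest weight vectors.
\end{remark}

\subsection{Organization}
In \S\ref{sec:modular} we state the facts we use about Hilbert modular forms, and construct Katz expansions and coordinates that almost commute with the Hecke operators. In \S\ref{sec:sen} we bound the dimension of $\cZ$ and show that overconvergent forms define distributions on it. The main estimate is in \S\ref{sec:propagation}. The results above are deduced in \S\ref{sec:proofs}.

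\section{Constructions on Hilbert modular varieties}\label{sec:modular}

\subsection{Conventions}
We enlarge $E$ whenever convenient, and we extend scalars from $E$ to $C$ without changing notation. Irreducible components are geometric, and all radii lie in $p^{\Q}$. We write $B(R)$ for the closed $d$-dimensional polydisc of radius $R$. Each component of $\cW$ is an open unit polydisc centered at a character of finite order. A \emph{disc} $U\subset\cW$ is a closed polydisc with the same center. The norm on $\cO(U)$ is multiplicative, and the locally algebraic weights are Zariski dense in $U$. The letters $c$ and $\delta$ denote large and small positive constants that may change from line to line.

\subsection{Overconvergent modular forms}
We recall the standard theory in the notation of \cite{Howe}.

\subsubsection{The period map}\label{sss:period}
Let $X$ be the minimally compactified Hilbert modular variety for $\GL_2/F$, of tame level $K_1(\fn)$ and infinite level at $p$. The Hodge-Tate period map $X\to\prod_\tau\bbP^1$ gives coordinates $z=(z_\tau)$. They are invariant under $\GL_2(\A_f^{(p)})$, acting on the tower of tame levels, and
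\[ \gamma\cdot z=\frac{az+c}{bz+d}\quad\text{for }\gamma=\begin{bmatrix}a&b\\c&d\end{bmatrix}\in\GL_2(F\otimes\Q_p). \]
Let $X_n$ be the locus where all $|z_\tau|\le|p^n|$. For $n$ large it is affinoid perfectoid, it is the preimage of affinoids at finite level, and the functions on these affinoids are dense in $\cO(X_n)$. See \cite[Theorem 4.1.1]{Scholze}, \cite{HJ} and \cite[\S4.4]{BP}.

Let $\bX$ be the quotient of $X$ by $\GL_2(\cO_p)$ and the center $\A_f^\times$; it is a projective variety. The stabilizer of $X_n$ in $\GL_2(\cO_p)$ is $\Gamma_0(p^n)$, and distinct translates of $X_n$ are disjoint. Thus the image $V_n\subset\bX$ of $X_n$ is the affinoid $X_n/\Gamma_0(p^n)\A_f^\times$. The $V_n$ form a basis of strict neighborhoods of the ordinary locus $V_\infty$.

\subsubsection{The sheaf of cusp forms}\label{sss:sheaf}
Let $U$ be a disc with universal character $\kappa$. For $n$ large, put
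\[ J_\kappa(\gamma)=\kappa\big(\det\gamma/(bz+d)^2\big)\,\psi(bz+d)\in\cO(X_n\times U)^\times. \]
Let $S_U(n)$ be the space of bounded functions $f$ on the complement of the boundary in $X_n\times U$ that have central character $\psi$, have vanishing constant terms, and satisfy $\gamma f=J_\kappa(\gamma)f$ for $\gamma\in\Gamma_0(p^n)$. It is a Banach space for the supremum norm $\|\cdot\|_n$. The same definition on the fiber $z=0$, that is, on the Igusa tower, gives the space $\V_U$ of Katz forms, with norm $\|\cdot\|_\infty$.

By \cite{BHW}, these are the cusp forms of Andreatta, Iovita and Pilloni. We use the following consequences of \cite[\S\S3--4]{AIP} (see also \cite{AIP2}).
\begin{enumerate}
\item For $n_0$ large there is a coherent sheaf $\cS$ on $V_{n_0}\times U$, defined over $E$, whose sections over $V_n\times U$ are $S_U(n)$ for $n\ge n_0$, and whose sections over $V_\infty\times U$ are $\V_U$.
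\item The sheaf $\cS$ is flat over $U$, and its formation commutes with base change in $U$.
\item The sheaf $\cS$ and its fibers over points of $U$ are torsion free. Away from the cusps, $\cS$ is a direct summand of the pushforward of a line bundle from a smooth finite cover.
\end{enumerate}
Indeed, $\cS$ is cut out by a finite group from the pushforward of the cuspidal line bundle on a toroidal compactification of neat level, and the higher direct images of this line bundle on the minimal compactification vanish.

For $\kappa:\Sp A\to U$ we therefore have $S_\kappa(n)=S_U(n)\widehat\otimes_{\cO(U)}A$ and $\V_\kappa=\V_U\widehat\otimes_{\cO(U)}A$, and we set $S_\kappa^\dagger=\varinjlim_n S_\kappa(n)$. In particular, a form of weight $\kappa\in U(C)$ lifts to $S_U(n)$ for $n$ large.

\subsubsection{Fourier coefficients}\label{sss:fourier}
Write $n(b)$ for the upper unipotent matrix with entry $b$. Let $f$ be a cuspidal function on the Igusa tower, invariant under $n(\cO_p)$, with our tame level and central character. Let $a_1(f)$ be its first Fourier coefficient at the standard cusp, and set $W_f(y)=a_1(\mathrm{diag}(y,1)f)$ for $y\in\A_f^\times$. We normalize $a_1$ so that
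\[ W_{n(b)f}(y)=\mathbf{e}(by)W_f(y) \]
for an additive character $\mathbf{e}$ of conductor $\widehat{\cO}_F$. Then $W_f$ is supported on integral ideles, and in weight $\kappa$ we have $W_f(uy)=\kappa(u_p)W_f(y)$ for $u\in\widehat\cO_F^\times$. The functional $a_1$ on $\V_U$ is defined over $E$. The $q$-expansion principle, which follows from the irreducibility of the Igusa tower over each component, states that
\begin{equation}\label{eq:qexp} \|f\|_\infty=\sup_y\|W_f(y)\|. \end{equation}
See \cite{DR}, \cite{Katz} and \cite[Chapter 4]{Hida}.

Let $\bT$ be the polynomial algebra over $\cO_E$ in the $T_\fl$ for $\fl\nmid p\fn$, where $T_\fl$ is $\Nm\fl^{-1}$ times the usual double coset operator. It is spanned by the operators $T_\fa$, and $a_1(T_\fa f)=W_f(y)$ whenever $y$ generates $\fa$ and $y_v=1$ for $v\mid p\fn$.

\subsubsection{Depletion, twists and theta operators}\label{sss:operators}
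For $b\in F\otimes\Q_p$ and $n$ large, we let $n(b)$ act on forms of weight $\kappa$ by $f\mapsto J_\kappa(n(b))^{-1}n(b)f$. The correcting factor is $1$ on $z=0$. With this convention, put
\[ e=\prod_{v\mid p\fn}\Big(1-\frac1{\Nm v}\sum_{b\in v^{-1}\cO_v/\cO_v}n(b)\Big). \]
Each sum is an average over the group obtained from the level at $v$ by allowing the upper right entry to lie in $v^{-1}\cO_v$; for $v\mid\fn$ this uses \ref{ss:notation}(4). So $e$ is an idempotent on $S_U(n)$ for $n$ large, and it commutes with $\bT$. It multiplies $W_f$ by the indicator function of the ideles that are units at $p\fn$. Hence $e\V_\kappa=\V_\kappa^\dep$ and $eS_\kappa^\dagger=S_\kappa^{\dagger,\dep}$.

For $\kappa\in\cW(C)$, there are two ways to change the weight of a depleted overconvergent form without changing the numbers $a_1(T_\fa f)$.
\begin{enumerate}
\item \emph{We may multiply $\kappa$ by a character $\chi$ of finite order.} Write $\chi$, extended by zero to $\cO_p$, as a finite sum $\sum c_b\mathbf{e}(b\,\cdot)$, and apply $\sum c_bn(b)$.
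\item \emph{If $\kappa$ is locally algebraic and $k_\tau\le0$, we may multiply $\kappa$ by $\tau^{1-k_\tau}$.} Apply the operator $\theta_\tau^{1-k_\tau}$ of the dual BGG complex \cite[\S2]{TX}. It is an algebraic differential operator, so it preserves overconvergence. Up to a non-zero constant, it multiplies $W_f(y)$ by $\tau(y_p)^{1-k_\tau}$.
\end{enumerate}

\subsection{Katz expansions}

\subsubsection{The Hasse invariant}\label{sss:hasse}
The Hodge bundle is ample on the integral minimal compactification. By Noether normalization we can therefore choose integral modular forms $H,H_1,\dots,H_d$ without common zeros modulo $p$, with trivial central character and with a common weight $\nu$, such that $H$ lifts a power of the Hasse invariant. Here $\nu$ is a positive power of $\Nm^{p-1}$. They define a finite map $\phi:\bX\to\bbP^d$. In the coordinates $u_i=H_i/H$, put $V(R)=\phi^{-1}(B(R))$. Then $V(1)=V_\infty$, and the $V(R)$ for $R>1$ form another basis of strict neighborhoods of $V_\infty$.

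As a function on the Igusa tower, $H$ is congruent to $1$. So $\|H-1\|_n<1$ for $n$ large, and $H^{p^M}\to1$ uniformly on $X_n$ as $M\to\infty$.

If $\kappa$ is locally algebraic and $R\ge1$ is close to $1$, then \emph{the quotients $g/H^j$, with $g$ a classical cusp form of weight $\kappa\nu^j$, are dense in the forms of weight $\kappa$ on $V(R)$}. To see this, pass to a finite level that trivializes the finite order part of the weight. There the cusp forms are sections of an algebraic coherent sheaf, and the preimage of $V(R)$ is a Weierstrass domain in the affine variety $H\neq0$. Extend a given form by zero to this preimage, approximate it by algebraic sections, and average.

\begin{lemma}\label{lem:expansion}
Let $U$ be a disc, and suppose that $\cS$ is defined on $V(R_0)\times U$ with $R_0>1$. There is a map $\lambda:\phi_*\cS\to\cO^{\oplus r}$ of coherent sheaves on $B(R_0)\times U$, defined over $E$, with the following properties. Write $\lambda(f)=\sum_\alpha\lambda_\alpha(f)u^\alpha$.
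\begin{enumerate}
\item For every $\kappa:\Sp A\to U$, the map $S_\kappa^\dagger\to\V_\kappa$ is injective. Its image consists of the $f$ such that $\|\lambda_\alpha(f)\|\le cp^{-\delta|\alpha|}$ for some $c,\delta>0$.
\item If $1<R^2\le R_0$, $V_n\subset V(R)$, and $V(R^2)\subset V_m$, then
\begin{equation}\label{eq:three-circles}
\|f\|_n^2\le c\,\|f\|_\infty\|f\|_m\quad\text{for all }f\in S_U(m).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take the components of $\lambda$ to be generators of the dual of $\phi_*\cS$. A finite map between smooth spaces of the same dimension is flat. So by \ref{sss:sheaf}(3), $\phi_*\cS$ is locally free away from the images of the cusps, and there $\lambda$ is a locally split injection. The fibers of $\phi_*\cS$ over $U$ are torsion free, so $\lambda$ is injective on every fiber. By the fiberwise criterion for flatness, $\lambda$ is injective and its cokernel is flat over $U$. Hence $\lambda$ stays injective after base change to $A$.

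This gives the injectivity in (1), and it is clear that the coefficients of an overconvergent form decay. Conversely, suppose that $\lambda(f)$ converges on $B(R)\times\Sp A$ with $R>1$. Its image in the cokernel is supported on a closed analytic subset disjoint from $B(1)\times\Sp A$. By the maximum principle, this subset is disjoint from $B(R')\times\Sp A$ for some $R'>1$. Thus $f$ extends to $V(R')$.

An injection of finite modules over an affinoid algebra is a closed embedding. So on each of $V(1)$, $V(R)$ and $V(R^2)$, the norm of $f$ is equivalent to the Gauss norm of $\lambda(f)$. Part (2) follows from the logarithmic convexity of Gauss norms.
\end{proof}

We call $\lambda$ a \emph{Katz expansion} over $U$.

\subsection{The Hecke algebra}\label{ss:hecke}
Consider the depleted classical eigenforms of all locally algebraic weights with all $k_\tau\ge2$. We call their eigensystems the \emph{classical points}. The big Hecke algebra $\T$ is the closure of the image of $\bT$ in the product of their coefficient rings. It is compact, reduced and flat over $\cO_E$, and the classical points are Zariski dense in its spectrum. We include a proof of the Katz-Hida duality in this normalization.

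\begin{lemma}\label{lem:katz}
The map $f\mapsto(t\mapsto a_1(tf))$ identifies $e\V_\kappa$ with $\Hom_{\cO_E}^\cts(\T,A)$.
\end{lemma}

\begin{proof}
By base change it suffices to treat $A=\cO(U)$. Linear combinations of the $n(b)$ multiply $W_f$ by any locally constant function of $y_p\in\cO_p$. By (\ref{eq:qexp}) we can pass to the limit and multiply by any continuous function, for instance by a ratio of two weights extended by zero. So the sequences $(a_1(T_\fa f))_\fa$ of depleted forms make up a space $\mathcal{V}\widehat\otimes_CA$, where $\mathcal V$ is a closed space of bounded sequences that does not depend on the weight.

The space $\mathcal V$ contains the classical points. They span a dense subspace by \ref{sss:hasse}, because $g/H^j$ is the limit of the classical forms $gH^{p^M-j}$. Finally, no non-zero element of $\T$ vanishes at all classical points. By the duality between compact flat $\cO_E$-modules and $E$-Banach spaces, their closed span is $\Hom^\cts_{\cO_E}(\T,C)$.
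\end{proof}

\subsection{Almost invariant coordinates}

\begin{lemma}\label{lem:coordinates}
Let $U$ be a disc, and let $n>m$ with $m$ large. There is a tuple $h=(h_\tau)$ of functions on $V_m$ with the following properties.
\begin{enumerate}
\item The affinoid $V_n$ is a union of connected components of $\{|h|\le1\}\subset V_m$, and $h:V_n\to B(1)$ is finite.
\item There are real numbers $\eta_M\to0$ such that, for all $t\in\bT$, all $g\in S_U(n)$, and all $P$ in the Tate algebra $\cO(U)\langle Y_1,\dots,Y_d\rangle$,
\begin{equation}\label{eq:commutator}
\big\|te\big(P(h^{p^M})g\big)-P(h^{p^M})\,teg\big\|_n\le\eta_M\|P\|\,\|g\|_n.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\tau$, and choose a function $z'$ of finite level on $X_m$ with $\|z'-z_\tau\|_m<|p^n|$. Let $\gamma$ run over representatives for the finitely many cosets of its stabilizer in $\Gamma_0(p^m)\A_f^\times$. Put $\zeta=z_\tau/p^n$ and $c_\gamma=\tau(c/a)/p^n$. The formula for $\gamma\cdot z$ gives
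\[ \gamma z'=p^n\tau(a/d)\big((\zeta+c_\gamma)(1+\epsilon_\gamma)+\epsilon'_\gamma\big),\qquad \|\epsilon_\gamma\|_m,\ \|\epsilon'_\gamma\|_m<1. \]
Let $h_\tau$ be the product of the $\gamma z'$, divided by the constants $p^n\tau(a/d)$ and by those $c_\gamma$ with $|c_\gamma|>1$. It is invariant, so it is a function on $V_m$. Moreover,
\begin{equation}\label{eq:h-approx} \Big\|h_\tau-\prod_{|c_\gamma|\le1}(\zeta+c_\gamma)\Big\|_n<1, \end{equation}
and $|h_\tau|>1$ wherever $|\zeta|$ is slightly larger than $1$. This proves the first claim of (1). Since $V_n$ lies in the interior of $V_m$, it follows that $h:V_n\to B(1)$ has no boundary. A map of affinoids with no boundary is finite \cite[Corollary 2.5.13]{Berk}.

Let $\gamma$ be the product of an element of $\GL_2(\A_f^{(p)})$ and an element $n(b)$ with $b\in p^{-1}\cO_p$. Then $\|\gamma\zeta-\zeta\|_n\le|p^{n-1}|$. By (\ref{eq:h-approx}), $\|\gamma h_\tau-h_\tau\|_n$ is bounded by a constant less than $1$ that does not depend on $\gamma$. So $\gamma h_\tau^{p^M}-h_\tau^{p^M}\to0$, uniformly in $\gamma$. Each operator $te$ is a finite sum of such $\gamma$, multiplied by functions that are bounded independently of $t$. This proves (2).
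\end{proof}

\section{Constructions on the Sen locus}\label{sec:sen}

\subsection{Galois representations}\label{ss:galois}
We use geometric Frobenius elements, and we give the cyclotomic character $\chi_{\mathrm{cyc}}$ weight $1$. A classical point $x$ of weight $\kappa$ has an irreducible Galois representation $\rho_x$, unramified outside $p\fn$, with Frobenius traces $T_\fl(x)$ and determinant $\psi\chi_{\mathrm{cyc}}$. It is de Rham at $p$, with $\tau$-weights
\begin{equation}\label{eq:weights} \Lie_\tau\kappa\quad\text{and}\quad w+1-\Lie_\tau\kappa=\Lie_\tau\kappa+1-k_\tau, \end{equation}
and it satisfies local-global compatibility at all finite places; see \cite{Skinner} and the references there.

These representations give a two-dimensional determinant with values in $\T$. Only finitely many residual eigensystems occur, so $\T$ is a finite product of complete noetherian local rings \cite{Che}. Over an affinoid in $\cX$, the faithful quotient of the group algebra is a finite algebra. Sen's theory for Banach algebras \cite{Sen} applies to it and gives the polynomials $P_\tau$; compare \cite[\S4]{PanNote}. The two roots of $P_\tau$ have sum $w+1$.

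The space $\cX$ is reduced, and its irreducible components correspond to those of $\operatorname{Spec}\T[1/p]$ \cite[Theorem 2.3.1]{Conrad}. So each component contains a classical point lying on no other component. Let $\cX^\circ\subset\cX$ be the Zariski open set where $\cX$ is smooth and every $P_\tau$ has distinct roots. It is dense by (\ref{eq:weights}). Let $\cZ^\circ$ be its preimage in $\cZ$.

\begin{lemma}\label{lem:cover}
The space $\cZ$ is reduced, and $\cZ^\circ$ is smooth and Zariski dense in it. Each connected component of $\cZ^\circ$ surjects onto a connected component of $\cX^\circ$.
\end{lemma}

\begin{proof}
Adjoining a root of each $P_\tau$ gives a finite flat cover $\cX'\to\cX$, which is \'etale over $\cX^\circ$. So $\cX'$ is reduced, and the preimage of $\cX^\circ$ is dense in it. The map $\cZ\to\cX'$ is a pullback of the map $\Lie$ from $\cW$ to affine $d$-space. Over any closed polydisc, $\Lie$ is a disjoint union of finite \'etale covers, as is the $p$-adic logarithm. Hence $\cZ\to\cX'$ is \'etale, and over any affinoid in $\cX^\circ$ the space $\cZ^\circ$ is a disjoint union of finite \'etale covers. All the claims follow.
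\end{proof}

\begin{lemma}\label{lem:tangent}\hfill
\begin{enumerate}
\item If $y=(x,\kappa)\in\cZ$ and $x$ is classical without complex multiplication, then the kernel of the map of tangent spaces $T_y\cZ\to T_\kappa\cW$ has dimension at most $d$.
\item A component of $\cX$ all of whose classical points have complex multiplication has dimension at most $d$.
\item We have $\dim\cZ=\dim\cX\le2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the map $\cZ\to\cX$ is \'etale at $y$. Let $G$ be the Galois group of the maximal extension of $F$ unramified at the finite places not dividing $p\fn$, and let $\mathfrak g=\operatorname{ad}^0\rho_x$. Since $\rho_x$ is irreducible and $\T$ is generated by traces, $T_x\cX$ embeds into $H^1(G,\mathfrak g)$. Newton and Thorne \cite[Theorem B]{NT} proved that $H^1_f(F,\mathfrak g)=0$ for every regular algebraic cusp form without complex multiplication and every $p$. The local components of the form are generic, so $H^1_f=H^1_g$ at $v\mid p$, and $H^1_f=H^1$ at $v\nmid p$ \cite[\S1]{NT}. We obtain an injection
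\[ T_x\cX\hookrightarrow\bigoplus_{v\mid p}H^1(F_v,\mathfrak g\otimes_{\Q_p}B_{\mathrm{dR}}^+). \]
A first order deformation with constant Sen weights is Hodge-Tate, because these weights are distinct integers for each $\tau$. Its class therefore dies in each $H^1(F_v,\mathfrak g\otimes C)$, and so it comes from $\bigoplus_vH^1(F_v,\mathfrak g\otimes\mathrm{Fil}^1B_{\mathrm{dR}}^+)$. By Tate's computation of the cohomology of $C(i)$, the dimension of this space over the coefficient field is at most the number of negative labeled weights of $\mathfrak g$. That number is $d$.

For (2), the points with complex multiplication are induced from characters of finitely many CM extensions $K/F$. The determinant fixes the restriction of such a character to $\cO_p^\times$, and $(\cO_K\otimes\Z_p)^\times/\cO_p^\times$ has dimension $d$. So these characters lie in finitely many deformation spaces of dimension at most $d$. Induction is a finite map from these to the deformation space of the determinant, since the values of a character are roots of the characteristic polynomials of its induction. This proves (2).

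Part (3) follows from (1), (2), and the description of $\cZ\to\cX$ in the previous proof.
\end{proof}

\subsection{Overconvergent forms are distributions}
The next two lemmas follow the ideas of \cite{PanNote}.

\begin{lemma}\label{lem:analytic}
Let $U$ be a disc. For $n$ large, the action of $\bT$ on $eS_U(n)$ extends to an action of $\T$ that is continuous for the operator norm. Consequently it extends to a continuous action of $\cO(\cX)$.
\end{lemma}

\begin{proof}
Fix a large $m$ and an $R>1$ with $V(R^2)\subset V_m$. Let $n>m$ satisfy $V_n\subset V(R)$, and let $h$ be as in Lemma \ref{lem:coordinates}. By part (1) of that lemma, $S_U(n)$ is a finite module over $\cO(U)\langle h\rangle$, and the image of $S_U(m)$ is dense in it. So we may choose generators $g_i$ coming from $S_U(m)$. By the open mapping theorem, every $g\in S_U(n)$ can be written as $\sum P_i(h)g_i$ with $\|P_i\|\le c\|g\|_n$. Regrouping terms, for every $M$ we get
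\[ g=\sum_i\sum_{\beta\in[0,p^M)^d}P_{i,\beta}(h^{p^M})\,h^\beta g_i,\qquad\|P_{i,\beta}\|\le c\|g\|_n, \]
with $c$ independent of $M$. By (\ref{eq:commutator}), for $t\in\bT$ we have
\[ \|teg\|_n\le c\|g\|_n\max\Big(\eta_M,\ \max_{i,\beta}\|te(h^\beta g_i)\|_n\Big). \]
Choose $M$ so that $\eta_M$ is as small as we like. As $t\to0$ in $\T$, the finitely many norms $\|te(h^\beta g_i)\|_\infty$ tend to $0$ by Lemma \ref{lem:katz} and (\ref{eq:qexp}), while the norms $\|te(h^\beta g_i)\|_m$ stay bounded. By (\ref{eq:three-circles}), $\|te(h^\beta g_i)\|_n\to0$. This proves the continuity.

Now write a local factor of $\T$ as a quotient of $\cO_E[[x]]$, where $x=(x_i)$ is a finite set of variables. Each $x_i$ acts with spectral radius less than $1$. So every power series that converges on the open unit polydisc acts.
\end{proof}

\begin{lemma}\label{lem:sen}
Let $U$ be a disc with universal character $\kappa$. The elements $P_\tau(\Lie_\tau\kappa)$ kill $eS_\kappa^\dagger$.
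\end{lemma}

\begin{proof}
It is enough to check this on Fourier coefficients. By Zariski density we may then specialize to a locally algebraic weight $\kappa\in U(C)$. By \ref{sss:hasse} and continuity, it suffices to treat $ef$ with $f=g/H^j$ and $g$ classical.

Put $\kappa_M=\kappa\nu^{p^M}$, and take $n$ large. Multiplication by $H^{p^M}$ is an isometry from $S_\kappa(n)$ onto $S_{\kappa_M}(n)$. Since $H^{p^M}\to1$ and $J_{\kappa_M}\to J_\kappa$ uniformly, we have
\[ H^{-p^M}\circ te\circ H^{p^M}\to te \]
in operator norm. The convergence is uniform in $t\in\bT$, and hence in $t\in\T$. In particular, a fixed power of each $x_i$ acts with norm at most $|p|$ on $eS_{\kappa_M}(n)$ for all large $M$. The convergence therefore holds for each $t\in\cO(\cX)$. Applying it to the coefficients of $P_\tau$ gives
\[ P_\tau(\Lie_\tau\kappa)\,ef=\lim_MH^{-p^M}P_\tau(\Lie_\tau\kappa_M)\,e(gH^{p^M-j}). \]
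For $M$ large, $e(gH^{p^M-j})$ is a sum of classical eigenforms of weight $\kappa_M$. So the right-hand side is zero by (\ref{eq:weights}).
\end{proof}

\section{Propagation of overconvergence}\label{sec:propagation}

\subsection{A consequence of Izumi's inequality}
We use Izumi's inequality in the form due to Rees \cite{Rees} (see also \cite[Theorem 1.2]{HS}): if $v$ and $v'$ are divisorial valuations centered on the maximal ideal of a complete noetherian local domain, then $v\le cv'$ on that domain. The next lemma is a variant of the known fact that a filtration of positive multiplicity is linearly bounded; see \cite{BLQ}. Our ideals need not form a multiplicative filtration, so we give the proof.

\begin{lemma}\label{lem:izumi}
Let $(B,\fm)$ be a complete noetherian local domain, flat over $\cO_E$ and with the same residue field, of dimension at most $D$. Let $I_\ell$, for $\ell\ge1$, be ideals such that
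\[ \fm^{c\ell}\subset I_\ell\quad\text{and}\quad\length(B/I_\ell)\ge\ell^D. \]
Then $\dim B=D$. Moreover, for each affinoid $Y_0$ in the generic fiber of $B$, there is a $\delta>0$ such that $\sup_{Y_0}|b|\le p^{-\delta\ell}$ for all $\ell$ and all $b\in I_\ell$.
\end{lemma}

\begin{proof}
The length of $B/\fm^{c\ell}$ is $O(\ell^{\dim B})$, so $\dim B=D$. Choose a subring $B_0=\cO_E[[y_1,\dots,y_{D-1}]]$ over which $B$ is finite, say with $r$ module generators. Let $\fm_0$ be its maximal ideal, and let $\ord$ be the $\fm_0$-adic valuation.

Let $0\ne b\in I_\ell$. Since $B_0$ is normal, the characteristic polynomial of $b$ has coefficients in $B_0$, and the norm $b_0$ of $b$ lies in $B_0\cap bB$. Therefore
\[ \ell^D\le r\cdot\length\big(B_0/(b_0,\fm_0^{c\ell})\big)\le r\cdot\ord(b_0)\,(c\ell)^{D-1}, \]
so that $\ord(b_0)\ge\delta\ell$.

The finitely many extensions $v_i$ of $\ord$ to the fraction field of $B$ are divisorial valuations centered on $\fm$. The valuations of the roots of the characteristic polynomial are the numbers $v_i(b)$, with multiplicities, and their sum is $\ord(b_0)$. By Izumi's inequality, \emph{every} $v_i(b)$ is at least $\delta\ell$, after decreasing $\delta$. Hence the $j$th elementary symmetric function of the roots has order at least $j\delta\ell$. On $Y_0$, the elements of $\fm_0$ are bounded by some $\rho<1$. As $b$ satisfies its characteristic polynomial, $|b|\le\rho^{\delta\ell}$ on $Y_0$.
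\end{proof}

\subsection{The length estimate}\label{ss:length}
We work with one local factor of $\T$, presented as a quotient of $\cO_E[[x]]$, and we absorb its idempotent into $e$. We also work with one component of $\cW$, with coordinates $s=(s_1,\dots,s_d)$. The corresponding part of $\cZ$ is a closed subspace of the open unit polydisc in the variables $(x,s)$.

Fix a disc $U$. Choose a large $m$, then $R>1$ with $V(R^2)\subset V_m$, and then $n>m$ with $V_n\subset V(R)$. Let $\pi_1,\pi_2$ be non-zero elements of the maximal ideal of $\cO_E$. We assume that $|\pi_2|$ exceeds the radius of $U$, and that $|\pi_1|$ exceeds the spectral radii of the $x_i$ on both $eS_U(m)$ and $eS_U(n)$; this is possible by Lemma \ref{lem:analytic}. Then
\[ \Lambda=\cO_E[[x/\pi_1,\,s/\pi_2]] \]
acts on both spaces by uniformly bounded operators, compatibly with restriction. The elements of $\fm_\Lambda^\ell$ act with norm at most $cp^{-\delta\ell}$. Let $L$ be the $\Lambda$-module generated by the unit ball of $eS_U(m)$; it is bounded.

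\begin{proposition}\label{prop:length}
Let $t\in\Lambda$ satisfy $a_1(tL)\ne0$, and define ideals
\[ J_\ell=\{b\in\Lambda\;:\;\|a_1(btg)\|\le p^{-\ell}\text{ for all }g\in L\}. \]
There is an integer $c$ such that $\fm_\Lambda^{c\ell}\subset J_\ell$ and $\length(\Lambda/J_{c\ell})\ge\ell^{2d+1}$ for all $\ell\ge1$.
\end{proposition}

\begin{proof}
The inclusion follows from the bound on the action of $\fm_\Lambda^\ell$. For the length, fix $g\in L$ with $a_1(tg)\neq0$, and let $h$ be as in Lemma \ref{lem:coordinates}. No constant below depends on $\ell$.

\emph{Step 1: many independent forms on $V_n$.} The module $S_U(n)$ is finite and torsion free over the Tate algebra $\cO(U)\langle h\rangle$. So it has a linear functional to this algebra that is non-zero on $tg$, and this functional is automatically bounded. Since the Gauss norm is multiplicative, there is a $\delta_0>0$ with
\[ \|P(h)\,tg\|_n\ge\delta_0\|P\| \]
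for all $P\in\cO(U)\langle Y_1,\dots,Y_d\rangle$. The same bound then holds with $h^{p^M}$ in place of $h$, for every $M$.

The operator $te$ on $S_U(n)$ is a norm limit of $E[s]$-linear combinations of the operators that appear in (\ref{eq:commutator}). Choose one such combination within distance less than $\delta_0/\|g\|_n$ of $te$, and then choose $M$ large. We get
\[ \big\|te\big(P(h^{p^M})g\big)-P(h^{p^M})\,tg\big\|_n<\delta_0\|P\|\quad\text{for all }P\ne0. \]
Fix this $M$, and put $g_\beta=te(h^{p^M\beta}g)$ for the $\ell^d$ multi-indices $\beta\in[0,\ell)^d$. For every vector $v=(v_\beta)$ with entries in $\cO(U)$, the ultrametric inequality gives
\[ \Big\|\sum v_\beta g_\beta\Big\|_n\ge\delta_0\|v\|. \]

\emph{Step 2: they stay independent on the ordinary locus.} The functions $h_\tau$ are bounded on $V_m$. So $g_\beta\in p^{-c\ell}tL$, and in particular $\|g_\beta\|_m\le p^{c\ell}$. By (\ref{eq:three-circles}) and (\ref{eq:qexp}),
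\begin{equation}\label{eq:zero-estimate}
\sup_\fa\Big\|\sum_\beta a_1(T_\fa g_\beta)\,v_\beta\Big\|=\Big\|\sum v_\beta g_\beta\Big\|_\infty\ge p^{-c\ell}\|v\|.
\end{equation}

\emph{Step 3: transposition.} View $(a_1(T_\fa g_\beta))_{\fa,\beta}$ as a matrix over the fraction field of $\cO(U)$, valued by the Gauss norm. Its entries are bounded, and it has rank $\ell^d$ by (\ref{eq:zero-estimate}). Choose $\ell^d$ rows $\fa_i$ whose minor has norm at least half the supremum of the norms of all maximal minors. Call the resulting square matrix $\Phi$. By Cramer's rule, every row is a combination of the chosen rows with coefficients of norm at most $2$. So (\ref{eq:zero-estimate}) shows that the entries of $\Phi^{-1}$ have norm at most $p^{c\ell}$. Applying this bound to row vectors gives
\[ \max_\beta\Big\|a_1\Big(\sum_i v_iT_{\fa_i}g_\beta\Big)\Big\|\ge p^{-c\ell}\max_i\|v_i\|\quad\text{for all }v_i\in\cO(U). \]

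\emph{Step 4: counting.} Lift the $T_{\fa_i}$ to $\cO_E[[x]]\subset\Lambda$. Consider the map
\[ \cO_E^{\ell^{2d}}\to\Lambda,\qquad(c_{i,\gamma})\mapsto b=\sum_i\sum_{\gamma\in[0,\ell)^d}c_{i,\gamma}s^\gamma T_{\fa_i}. \]
The norm of $\sum_\gamma c_{i,\gamma}s^\gamma$ on $U$ is at least $p^{-c\ell}\max_\gamma|c_{i,\gamma}|$. Since $g_\beta\in p^{-c\ell}tL$, Step 3 gives an integer $c_1$ with
\[ \sup_{g'\in L}\|a_1(btg')\|\ge p^{-c_1\ell}\max|c_{i,\gamma}|. \]
If $b\in J_{(c_1+1)\ell}$, it follows that every $c_{i,\gamma}$ is divisible by $p^\ell$. So $\Lambda/J_{(c_1+1)\ell}$ has $(\cO_E/p^\ell)^{\ell^{2d}}$ as an $\cO_E$-subquotient.
\end{proof}

\subsection{Decay along a component}\label{ss:decay}
For a point $y=(x,\kappa)$ of $\cX\times\cW$, let $f_y\in e\V_\kappa$ be the normalized eigenform given by Lemma \ref{lem:katz}.

Let $\lambda$ be a Katz expansion over a disc $U^+$. The components of the $\lambda_\alpha$ are uniformly bounded $\cO(U^+)$-linear functionals, defined over $E$, on
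\[ e\V_{U^+}=\Hom^\cts_{\cO_E}(\T,E)\,\widehat\otimes_E\,\cO(U^+). \]
As $E$ is discretely valued, $\Hom_{\cO_E}^\cts(\T,E)$ is a direct summand of the Banach space $\Hom_{\cO_E}^\cts(\cO_E[[x]],E)$. The latter has an orthonormal basis dual to the monomials. So there are $r$-tuples $b_\alpha$ of power series in $x$, whose coefficients are uniformly bounded functions on $U^+$ defined over $E$, such that
\begin{equation}\label{eq:b-alpha} \lambda_\alpha(f)=a_1(b_\alpha f) \end{equation}
for every depleted form $f$ with weight in $U^+$. Here the right-hand side is computed term by term. In particular $\lambda_\alpha(f_y)=b_\alpha(y)$.

\begin{proposition}\label{prop:propagation}
Let $y\in\cZ(\overline\Q_p)$, and suppose that $f_y$ is overconvergent.
\begin{enumerate}
\item The space $\cZ$ has dimension $2d$ at $y$.
\item Suppose also that $\cZ$ is smooth at $y$. Let $Y$ be the irreducible component through $y$, and let $Y_0\subset Y$ be an affinoid. For every sufficiently large disc $U^+$ and every Katz expansion over $U^+$, there are $c,\delta>0$ such that
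\[ \sup_{Y_0}|b_\alpha|\le cp^{-\delta|\alpha|}\quad\text{for all }\alpha. \]
In particular, $f_{y'}$ is overconvergent for every $y'\in Y(C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be a disc containing the weight $\kappa$ of $y$, and let $U^+=\{|s|\le|\pi_2|\}$ be strictly larger. Make the choices of \S\ref{ss:length}, taking $m$ so large that $f_y\in S_\kappa(m)$ and that the Katz expansion is defined on $V_m$. We are free to take $|\pi_1|$ as close to $1$ as we like. Let $\D=\{|x|<|\pi_1|,\,|s|<|\pi_2|\}$ be the generic fiber of $\Lambda$; we may assume that $y\in\D$.

Let $I=\{b\in\Lambda:a_1(bL)=0\}$. This is an ideal, and $\Lambda/I$ is flat over $\cO_E$. The equations of $\cX$ act as zero, and so do those of $\cZ$ by Lemma \ref{lem:sen}. So the zero locus of $I$ in $\D$ is contained in $\cZ$. Also, $\Lambda/I$ is a quotient of a completed local ring of a flat model of the affinoid $\cZ\cap\{|x|\le|\pi_1|,\,|s|\le|\pi_2|\}$. By Lemma \ref{lem:tangent}(3), we get $\dim\Lambda/I\le2d+1$.

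By \ref{sss:sheaf}, $f_y$ lifts to some $g\in eS_U(m)$. For $b\in\Lambda$, the value of $a_1(bg)$ at $\kappa$ is $b(y)$. So $I$ vanishes at $y$, and hence so does some minimal prime $\fp$ over $I$. Minimal primes are associated, so there is a $t\in\Lambda\setminus I$ with $\fp t\subset I$.

The ideals $J_\ell$ attached to this $t$ contain $\fp$. By Proposition \ref{prop:length}, Lemma \ref{lem:izumi} applies to $B=\Lambda/\fp$, with $D=2d+1$ and $I_\ell=J_{c\ell}/\fp$. So the generic fiber $Y_\fp$ of $B$ has pure dimension $2d$. It is a closed analytic subset of $\cZ\cap\D$ that passes through $y$. This proves (1).

If $\cZ$ is smooth at $y$, then $Y_\fp$ contains a neighborhood of $y$ in $\cZ$. It therefore contains the irreducible component of $\cZ\cap\D$ through $y$. That component contains $Y_0$ once $|\pi_1|$ and $|\pi_2|$ are close enough to $1$. Indeed, the normalization of $Y$ is connected, so the preimages of $y$ and $Y_0$ lie in a connected quasi-compact open subset of it, and we need only that the image of this subset lie in $\D$.

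After scaling $\lambda$, the components of all the $b_\alpha$ lie in $\Lambda$. The forms in $tL$ are uniformly bounded on $V(R^2)\times U$. By (\ref{eq:b-alpha}),
\[ \|a_1(b_\alpha tg)\|=\|\lambda_\alpha(tg)\|\le cR^{-2|\alpha|}\quad\text{for all }g\in L. \]
So for $|\alpha|$ large, the components of $b_\alpha$ lie in $J_\ell$ for some $\ell\ge\delta|\alpha|$. Lemma \ref{lem:izumi} now gives the decay on $Y_0$. The last claim follows from Lemma \ref{lem:expansion}(1).
\end{proof}

\section{Duality and the eigenvariety}\label{sec:proofs}

\subsection{Reaching every component}

\begin{lemma}\label{lem:all-components}
Every irreducible component of $\cZ$ contains a point $y\in\cZ^\circ(\overline\Q_p)$ such that $f_y$ is overconvergent.
\end{lemma}

\begin{proof}
Let $\cX_1$ be an irreducible component of $\cX$. The intersection $\cX_1\cap\cX^\circ$ is connected. So by Lemma \ref{lem:cover}, it suffices to find one $\overline\Q_p$-point $x$ of this intersection such that $f_y$ is overconvergent for \emph{every} $y\in\cZ$ above $x$.

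Apply Proposition \ref{prop:propagation}(1) to a classical eigenform whose eigensystem lies on $\cX_1$ and on no other component. This gives $\dim\cX_1=2d$. By Lemma \ref{lem:tangent}(2), $\cX_1$ contains a classical point $x_0$ without complex multiplication. Let $y_0=(x_0,\kappa_0)$ be a point of $\cZ$ such that $f_{y_0}$ is classical. The dimension of $\cZ$ at $y_0$ is $2d$. By Lemma \ref{lem:tangent}(1), it follows that $\cZ$ is smooth at $y_0$ and that $T_{y_0}\cZ\to T_{\kappa_0}\cW$ is surjective. In particular $y_0\in\cZ^\circ$, and the image in $\cW$ of any neighborhood of $y_0$ contains a neighborhood of $\kappa_0$.

The weights $\kappa_0\nu^{-p^M}$ tend to $\kappa_0$, and they have all $k_\tau\le0$ when $M$ is large. So the component through $y_0$ contains a point $y_1=(x,\kappa)\in\cZ^\circ(\overline\Q_p)$, with $x\in\cX_1$, whose weight is locally algebraic with all $k_\tau\le0$. By Proposition \ref{prop:propagation}(2), $f_{y_1}$ is overconvergent.

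The roots of $P_\tau$ at $x$ have sum $w+1$, so they are $\Lie_\tau\kappa$ and $\Lie_\tau\kappa+1-k_\tau$. The points of $\cZ$ above $x$ therefore have the weights
\[ \kappa\cdot\chi\cdot\prod_{\tau\in\Sigma}\tau^{1-k_\tau}, \]
where $\chi$ has finite order and $\Sigma$ is a set of embeddings. The corresponding forms are obtained from $f_{y_1}$ by the two operations of \ref{sss:operators}. Hence they are all overconvergent.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We may treat one local factor of $\T$ at a time. We may also assume that $\Sp A$ is connected, so that $\kappa$ maps to a disc $U$. The algebra $\cO(\cZ_\kappa)$ is the quotient of $\cO(\cX\times\Sp A)$ by the ideal generated by the $P_\tau(\Lie_\tau\kappa)$, and the image of $\T\otimes A$ is dense in it. So restriction to $\T$ embeds $\Hom^\cts_A(\cO(\cZ_\kappa),A)$ into $\Hom_{\cO_E}^\cts(\T,A)=e\V_\kappa$.

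Let $f\in eS_\kappa(n)=eS_U(n)\widehat\otimes_{\cO(U)}A$, with $n$ large. By Lemma \ref{lem:analytic}, the map $b\mapsto a_1(bf)$ is a continuous $A$-linear functional on $\cO(\cX\times\Sp A)$. By Lemma \ref{lem:sen}, it factors through $\cO(\cZ_\kappa)$.

Conversely, let $\mu\in\Hom_A^\cts(\cO(\cZ_\kappa),A)$, and let $f\in e\V_\kappa$ be the corresponding form. By continuity, $\mu$ extends to a bounded functional on $\cO(\cZ_0\times_\cW\Sp A)$ for some affinoid open $\cZ_0\subset\cZ$. This affinoid meets only finitely many components of $\cZ$. By Lemma \ref{lem:all-components} and Proposition \ref{prop:propagation}(2), there is a Katz expansion over a large disc $U^+\supset U$ such that
\[ \sup_{\cZ_0}|b_\alpha|\le cp^{-\delta|\alpha|}. \]
The affinoid $\cZ_0$ is reduced by Lemma \ref{lem:cover}, so the supremum norm defines the Banach topology of $\cO(\cZ_0)$. Using (\ref{eq:b-alpha}), we conclude that
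\[ \|\lambda_\alpha(f)\|=\|\mu(b_\alpha)\|\le cp^{-\delta|\alpha|}. \]
By Lemma \ref{lem:expansion}(1), $f$ is overconvergent. \qed

\subsection{Proof of Corollary \ref{cor:eigenvariety}}
Under Theorem \ref{thm:main}, a normalized eigenform is a functional whose restriction to $\T$ is a ring homomorphism. By density, this is the same as a continuous $A$-algebra homomorphism $\cO(\cZ_\kappa)\to A$, that is, a lift of $\kappa$ to $\cZ$. This proves (1).

The space $\cZ$ is reduced by Lemma \ref{lem:cover}. It has pure dimension $2d$ by Lemma \ref{lem:all-components} and Proposition \ref{prop:propagation}(1). For flatness, take local coordinates $s_i$ at a point of $\cW(C)$, and let $\kappa$ be the resulting weight over $A=C[s]/(s_1^N,\dots,s_d^N)$. The module $eS_\kappa^\dagger$ is flat over $A$ by \ref{sss:sheaf}(2). Since $A$ is artinian and Gorenstein, it is also injective, and Theorem \ref{thm:main} identifies it with $\Hom_C^\cts(\cO(\cZ_\kappa),C)$.

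Tensor a resolution of $C$ by finite free $A$-modules with $\cO(\cZ_\kappa)$. The result is a complex of Fr\'echet spaces of countable type. Its differentials have closed image, because they come from maps of coherent sheaves on a quasi-Stein space. Its dual computes $\mathrm{Ext}^*_A(C,eS^\dagger_\kappa)$, which vanishes in positive degrees. The Hahn-Banach theorem holds for spaces of countable type, so $\mathrm{Tor}_1^A(C,\cO(\cZ_\kappa))=0$. Thus $\cZ_\kappa$ is flat over $A$ for every $N$, and the local criterion for flatness completes the proof of (2).

For (3), applying (1) to an affinoid in $\cZ$ gives a common radius for all the eigenforms it parameterizes. Conversely, suppose that $f_y\in eS_\kappa(n)$ with $\kappa\in U(C)$, where $U$ and $n$ are fixed and $n$ is large. The space $eS_\kappa(n)$ is a quotient of $eS_U(n)$. So $|x_i(y)|$ is at most the spectral radius of $x_i$ on $eS_U(n)$, which is less than $1$ by Lemma \ref{lem:analytic}. All such $y$ therefore lie in one affinoid. \qed

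\subsection{Proof of Corollary \ref{cor:gouvea}}
If $y=(x,\kappa)$ lies in $\cZ$, then $f_y$ is overconvergent by Theorem \ref{thm:main}. Conversely, let $0\ne f\in S^\dagger_\kappa$ have eigensystem $x$. For $v\mid p\fn$, the operator $U_v$ preserves $S_\kappa^\dagger$, and up to a non-zero constant it translates $W_f$ by a uniformizer at $v$. After applying a suitable product of these operators, we may assume that $ef\ne0$. Then $ef$ is a multiple of $f_y$, so $y\in\cZ$ by Corollary \ref{cor:eigenvariety}(1). \qed

\end{document}
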